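\documentclass{llncs}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\Fac}{\mathit{Fac}}
\newcommand{\Fol}{\mathit{Fol}}
\newcommand{\End}{\mathit{End}}
\newcommand{\wait}{\mathit{wait}}
\newcommand{\idle}{\mathit{idle}}
\newcommand{\opp}{\mathit{opp}}
\newcommand{\mv}[1]{\xrightarrow{#1}}

\begin{document}

\title{When Determinization Can Be Skipped:\\
History-Determinism Is NP-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Synthesis and probabilistic model checking are usually based on deterministic
$\omega$-automata. Determinization can be skipped if the automaton at hand is
history-deterministic or, in the probabilistic case, good-for-MDPs. We
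determine the complexity of recognizing both properties. For parity automata,
history-determinism was known to be NP-hard and in PSPACE. We prove that it is
NP-complete, for nondeterministic as well as alternating automata. The
certificate is a probabilistic automaton with no more states than the given
one. It allows all choices to be resolved at random with linear memory,
although pure strategies can need exponential memory. For B\"uchi automata,
being good-for-MDPs was known to be PSPACE-hard and in EXPTIME. We prove that
it is EXPTIME-complete, even for weak automata that accept every word.
\end{abstract}

\section{Introduction}

To synthesize a controller from a formula of \emph{linear temporal logic
(LTL)}, or to check a \emph{Markov decision process (MDP)} against such a
formula, one builds an $\omega$-automaton for the formula and analyzes its
product with the system~\cite{BK08}. An arbitrary nondeterministic automaton
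can give a wrong answer here, since the right transition may depend on letters
that have not been produced yet. The classical remedy is Safra's
determinization~\cite{Saf88}, which is expensive.

Two lines of research try to reduce this cost. The first one keeps
determinism and improves the translation. K\v{r}et\'{\i}nsk\'y and
Esparza~\cite{KE12} translated a fragment of LTL directly to deterministic
automata. Babiak, Blahoudek, K\v{r}et\'{\i}nsk\'y, and
Strej\v{c}ek~\cite{BBKS13} covered a larger fragment by going through
alternating automata and transition-based generalized Rabin automata. Direct
translations now exist for all of LTL~\cite{EKS20}.

The second line asks how much determinism the applications really need. An
automaton is \emph{history-deterministic (HD)}, or good-for-games, if its
choices can be made correctly from the prefix read so far~\cite{HP06,Col09}.
Such automata can replace deterministic ones in synthesis and in probabilistic
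model checking~\cite{HP06,KMBK14}. They can be exponentially
smaller~\cite{KS15}, and the notion extends to alternating
automata~\cite{BL19}. For MDPs alone, the weaker property of being
\emph{good-for-MDPs (GFM)} is sufficient~\cite{HPSSTW20}.

Both properties are semantic, so they cannot be read off the transition
relation. The complexity of recognizing HD parity automata has been studied
since Henzinger and Piterman gave an exponential algorithm in
2006~\cite{HP06}. Polynomial algorithms were found for co-B\"uchi
automata~\cite{KS15} and for B\"uchi automata~\cite{BK18}. The 2-token theorem
of Lehtinen and Prakash~\cite{LP25} then gave polynomial time for every fixed
number of priorities, and polynomial space in general. Prakash~\cite{Pra24}
proved the general problem NP-hard. For GFM B\"uchi automata, Schewe, Tang, and
Zhanabekova~\cite{STZ23} proved PSPACE-hardness and membership in EXPTIME. To
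our knowledge, these are the best bounds known for the two problems.

In this paper, we close both gaps. The main result is that history-determinism
of parity automata is in NP. A strategy resolving the choices is not a short
certificate, since it can need exponential memory~\cite{KS15}. We obtain a
short certificate from an HD automaton $\mA$ with $n$ states in three steps:
\begin{enumerate}
\item The strategies resolving the disjunctions and the conjunctions of $\mA$
  are combined into an object that we call a \emph{duel}.
\item The priorities are removed from the duel one by one. Each removal
  produces a deterministic \emph{layer} whose vertices are identified by
  states of $\mA$.
\item The layers are assembled into a \emph{random automaton} with at most $n$
  states. It classifies the input correctly with probability one, even if the
  input is chosen by an adversary who watches the run.
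\end{enumerate}
Three tests in NP then establish that a guessed random automaton witnesses
history-determinism of $\mA$. The proof does not use the 2-token theorem.

Our results are thus the following. First, history-determinism is NP-complete
for nondeterministic and for alternating parity automata
(Theorem~\ref{thm:np}). Second, the choices of an HD parity automaton with $n$
states can be resolved almost surely with $n$ memory states
(Corollary~\ref{cor:mem}). Third, recognizing GFM automata is EXPTIME-complete
(Theorem~\ref{thm:gfm}). We also observe that the NP bound does not extend to
the generalized Rabin acceptance of~\cite{BBKS13} unless NP equals PSPACE.

Several ingredients come from earlier work. The layers and their probabilistic
reading are essentially the \emph{layered automata} of Casares, L\"oding, and
Walukiewicz~\cite{CLW26}, which generalize the minimal HD co-B\"uchi automata
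of Abu Radi and Kupferman~\cite{AK22}. In~\cite{CLW26}, small layered automata
are computed from deterministic or layered ones. A certificate requires a
bound in terms of the HD automaton itself, which we prove in
Section~\ref{sec:layers}. That proof uses the standard synchronizing word
argument for sofic shifts~\cite{LM95}. Resolving nondeterminism at random was
studied in~\cite{HPT25}. Our lower bounds let the automaton guess a move that
the input then confirms, as in the reductions of~\cite{KS15,KM19}.

\section{Preliminaries}\label{sec:prelim}

This section fixes the automata and graphs that we use, and states the known
results on games that we need.

\subsubsection{Parity Automata and History-Determinism}

A \emph{priority} is a natural number. The \emph{value} of a bounded infinite
sequence of priorities is $0$ if the least priority occurring infinitely often
is even, and $1$ otherwise. Given a language $L\subseteq\Sigma^\omega$, the
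\emph{value} of a word is $0$ if it belongs to $L$, and $1$ otherwise. We write
$c\equiv i$ for congruence modulo $2$.

An \emph{alternating parity automaton} is a tuple $\mA=(Q,\Sigma,\delta,q_I)$,
where $Q$ is a finite set of states, $q_I\in Q$, and each $\delta(q,a)$ is a
formula built with $\vee$ and $\wedge$ from atoms
$(c,q')\in\{0,\ldots,d\}\times Q$. After renumbering the priorities, $d$ is
linear in the size of $\mA$. The automaton is \emph{nondeterministic} if
$\wedge$ does not occur.

A \emph{step} from $q$ on a letter $a$ is made by two players, who descend
through $\delta(q,a)$. Player $0$ chooses at disjunctions and player $1$ at
conjunctions. When they reach an atom $(c,q')$, the priority $c$ is emitted and
the next step starts in $q'$. The steps on an infinite word form a \emph{run},
whose value is the value of its priorities. By $L(q)$ we denote the set of
words on which player $0$ can force a run of value $0$ from $q$. On all other
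words, player $1$ can force value $1$. We put $L(\mA)=L(q_I)$, and values of
words always refer to this language.

The \emph{letter game of player $i$} starts in $q_I$. In every round, the
opponent names a letter and then a step on this letter is made. Player $i$ wins
if the word has value $1-i$ or the run has value $i$. A winning strategy is
called a \emph{resolver}. The automaton is \emph{history-deterministic} if both
players have resolvers in their letter games~\cite{BL19}. In a
nondeterministic automaton, player $1$ wins trivially and we get the usual
notion. Letter games have finite arenas and $\omega$-regular objectives. Hence
they are determined, and the winner has a finite-memory winning
strategy~\cite{BL69}.

\subsubsection{Random Automata}

A \emph{random automaton} is a tuple $\mP=(U,\Sigma,\eta,r_I)$, where $U$ is a
finite set of states, $r_I\in U$, and each $\eta(r,a)$ is a pair $(c,T)$ of a
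priority and a nonempty set $T\subseteq U$. When reading $a$ in $r$, the
automaton emits $c$ and draws its next state uniformly from $T$.

A \emph{source} is a rule that chooses each input letter, possibly at random,
with knowledge of everything that has happened so far but not of future draws.
We say that $\mP$ is \emph{faithful} to $L$ if, for every source, the run of
$\mP$ almost surely has the same value as the input word.

We use two facts about finite stochastic systems in which moves carry two
priorities, so that a play produces two sequences of priorities.
\begin{description}
\item[(F1)] In a turn-based stochastic game, a player who can satisfy a Rabin
  objective almost surely can do so with a pure memoryless
  strategy~\cite{CAH05}. A disjunction of two parity objectives is a Rabin
  objective.
\item[(F2)] In an MDP, it is decidable in polynomial time whether some strategy
  gives two prescribed values to the two sequences with positive probability.
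  This happens iff some reachable end component has least priorities of the
  prescribed parities. It suffices to try all pairs of least priorities and to
  compute maximal end components~\cite[Chapter~10]{BK08}.
\end{description}

\subsubsection{Graphs}

All graphs are finite and directed, may have parallel edges, and have an edge
leaving every vertex. The empty graph is allowed. An infinite path in a
strongly connected graph is \emph{rich} if it contains every finite path of the
graph infinitely often. Every nonempty strongly connected graph has a rich
path.

A \emph{graph over $K$} is a graph $G$ together with a map that sends vertices
to vertices of $K$ and edges to edges of $K$, and preserves sources and
targets. A vertex or an edge lies \emph{above} its image. The image of a path
is its \emph{trace}, and a path of $K$ \emph{lifts} to $G$ if it is a trace. We
call $G$ \emph{deterministic} if at most one edge above a given edge $e$ leaves
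a given vertex $g$. The target of this edge is denoted by $g\cdot e$.

A \emph{valued graph} assigns a value in $\{0,1\}$ to each infinite path, in
such a way that a path has the same value as its suffixes. A graph over a
valued graph is valued through traces. The \emph{residual graph} of an
$\omega$-regular language $L$ has the vertices $u^{-1}L=\{w\mid uw\in L\}$ and,
for each letter $a$, an $a$-edge from $u^{-1}L$ to $(ua)^{-1}L$. A path that
starts in $u^{-1}L$ and is labelled by $w$ has the value of the word $uw$.

\section{From HD Automata to Duels}\label{sec:duel}

A resolver remains correct no matter how the opponent behaves. In particular,
it remains correct if the opponent uses a resolver too, but keeps replacing the
content of its memory. The following definition retains just this property.
Names stand for states of the automaton and plans for memory contents.

\begin{definition}
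A \emph{duel} over a valued graph $K$ consists of the following.
\begin{itemize}
\item A finite set of \emph{names}. Each name has a vertex of $K$, and each
  vertex of $K$ is the vertex of some name.
\item Finite sets $S_0,S_1$ of \emph{plans} of the two players. Each plan has a
  name, and each name belongs to some plan of each player. A \emph{pair} is an
  element of $S_0\times S_1$ whose two plans have the same name.
\item For each pair $(x_0,x_1)$ and each edge $e$ leaving the vertex of its
  name, one \emph{move} $(x_0,x_1)\mv{e,c}(x_0',x_1')$. Here $c$ is a priority,
  and $(x_0',x_1')$ is a pair whose name has the target of $e$ as its vertex.
\end{itemize}
An \emph{$i$-play} is an infinite sequence of moves in which every move starts
with the plan of player $i$ that the previous move ended with. Its edges form a
path of $K$, called its trace. For $i=0,1$ we require:
\begin{description}
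\item[$(*)$] If the trace of an $i$-play has value $i$, then its priorities
  have value $i$.
\end{description}
\end{definition}

\begin{lemma}\label{lem:duel}
Let $\mA$ be an HD automaton with $n$ states and priorities at most $d$. There
is a duel over the residual graph of $L=L(\mA)$ with at most $n$ names and
priorities at most $d$.
\end{lemma}
\begin{proof}
Fix finite-memory resolvers $\sigma_0,\sigma_1$. Call $(q,m)$ an
\emph{$i$-position} if some finite sequence of rounds consistent with
$\sigma_i$ ends in the state $q$ with memory $m$, and its letters form a word
$u$ with $u^{-1}L=L(q)$. The names are the states $q$ that have both a
$0$-position and a $1$-position. The vertex of $q$ is $L(q)$, and the plans of
player $i$ with name $q$ are the $i$-positions $(q,m)$.

Take a pair $((q,m_0),(q,m_1))$ with witnessing words $u_0,u_1$, and a letter
$a$. Let the two resolvers make a step on $a$ from these memory contents. They
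reach an atom $(c,q')$ with memory contents $m_0',m_1'$. If
$w\in a^{-1}L(q)$, then $u_0aw\in L$, so $\sigma_0$ forces value $0$ on $w$
from $q'$. If $w\notin a^{-1}L(q)$, then $u_1aw\notin L$, so $\sigma_1$ forces
value $1$ on $w$ from $q'$. Hence $L(q')=a^{-1}L(q)$. Thus
$((q',m_0'),(q',m_1'))$ is a pair, and this step defines the move.

The state $q_I$ is a name. Following the moves on a word $u$, we find a name
with vertex $u^{-1}L$. Finally, an $i$-play extends a finite play consistent
with $\sigma_i$ to an infinite one, whose word has the value of the trace. As
$\sigma_i$ is a resolver, $(*)$ holds.\qed
\end{proof}

\section{From Duels to Layers}\label{sec:layers}

In this section we remove the least priority from a duel. We fix a duel $\mD$
over $K$ whose priorities are all at least $j$, and let $i\in\{0,1\}$ be such
that $i\not\equiv j$. We use $x$ for plans of player $i$ and $y$ for plans of
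player $1-i$, and we write pairs as $(y,x)$.

We first cover the paths of value $i$ by deterministic graphs, with no control
over their size. Then we show that, after vertices with the same future are
merged, different vertices of these graphs can be given different names.

\subsection{A Cover of the Paths of Value $i$}

The pairs and moves of $\mD$ form a deterministic graph over $K$, and every
path of $K$ lifts to it. Each of its infinite paths is both a $0$-play and a
$1$-play. By $(*)$, its priorities have the same value as its trace.

For each priority $c\equiv i$, delete the moves of priority less than $c$ and
collect the strongly connected components that contain a move of priority $c$.
The resulting family has two properties.
\begin{description}
\item[(C1)] Every member is a strongly connected deterministic graph over $K$
  whose rich paths have value $i$.
\item[(C2)] Every path of $K$ of value $i$ has a suffix that lifts to some
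  member.
\end{description}
Let $\mC$ be an inclusion-minimal subfamily satisfying (C2). We regard its
members as disjoint graphs and forget their priorities.

For $G\in\mC$, let $\Fac(G)$ be the set of traces of nonempty finite paths of
$G$. For a vertex $g$, let $\Fol(g)$ be the set of traces of nonempty finite
paths starting in $g$. If $\Fac(G)\subseteq\Fac(G')$, then every infinite path
that lifts to $G$ lifts to $G'$ by K\"onig's lemma. Minimality therefore gives:
\begin{description}
\item[(C3)] If $G,G'\in\mC$ and $\Fac(G)\subseteq\Fac(G')$, then $G=G'$.
\end{description}

\subsection{Blocks}

A \emph{node} is a triple $(y,x,g)$, where $(y,x)$ is a pair and $g$ is a
vertex of a member of $\mC$ that lies above the vertex of the name of $(y,x)$.
This name is also the name of the node. If $g\cdot e$ is defined and
$(y,x)\mv{e,c}(y',x')$, then the node has the move
$(y,x,g)\mv{e,c}(y',x',g\cdot e)$.

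A \emph{block} is a nonempty set $R$ of nodes that is closed under moves and
has the following \emph{exchange property}:
\[
\text{if $(y,x,g),(y',x',g')\in R$ have the same name, then $(y,x',g')\in R$.}
\]
The priorities of $R$ are the priorities of the moves of its nodes. A member
$G$ \emph{occurs} in $R$ if some node of $R$ contains a vertex of $G$. In this
case every vertex of $G$ is contained in some node of $R$, because $R$ is
closed under moves and $G$ is strongly connected.

A \emph{switch} in $R$ leads from a node $(y,x,g)$ to any node of $R$ of the
form $(y,x',g')$. Switches preserve the name and contribute nothing to the
trace of a path. A block is \emph{connected} if its moves and switches make it
strongly connected. A block is \emph{settled} if
\begin{itemize}
\item exactly one member of $\mC$ occurs in it,
\item its priorities are greater than $j$, and
\item $\Fol(g)=\Fol(g')$ whenever its nodes $(y,x,g)$ and $(y',x',g')$ have the
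  same name.
\end{itemize}

The next two lemmas distinguish the two parities of the least priority. The
first one applies $(*)$ to player $i$, and the second one to the opponent.

\begin{lemma}\label{lem:shrink}
If the least priority $p$ of a block $R$ satisfies $p\not\equiv i$, then there
is a block $R'\subsetneq R$ in which the same members of $\mC$ occur.
\end{lemma}
\begin{proof}
For each $G$ occurring in $R$, consider the graph that has an edge from $(x,g)$
to $(x',g')$ for every move $(y,x,g)\mv{e,c}(y',x',g')$ in $R$ with $g$ in $G$.
Let $B_G$ be a bottom strongly connected component of this graph.

Every finite path of $G$ is the projection of a path of $B_G$. Hence a rich
path of $B_G$ projects to a rich path of $G$, and its trace has value $i$ by
(C1). This path is an $i$-play, so its priorities have value $i$. As it uses
every edge of $B_G$ infinitely often, $B_G$ has no edge of priority $p$.

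Let $R'$ consist of the nodes $(y,x,g)\in R$ such that $(x,g)$ lies in some
$B_G$. This set is closed under moves and inherits the exchange property. Every
member occurring in $R$ occurs in it. It has no move of priority $p$, so
$R'\neq R$.\qed
\end{proof}

\begin{lemma}\label{lem:settle}
If the least priority $p$ of a connected block $Y$ satisfies $p\equiv i$, then
exactly one member of $\mC$ occurs in $Y$, and $Y$ contains a settled block.
\end{lemma}
\begin{proof}
Take a rich path of $Y$, including switches. A switch does not change the plan
$y$, so the moves of this path form a $(1-i)$-play. Its priorities have value
$i$. By $(*)$, its trace cannot have value $1-i$, so it has value $i$. By (C2),
a suffix of the trace lifts to some $G\in\mC$. Since the path is rich,
\begin{equation}\label{eq:fac}
\text{every nonempty trace of a finite path of $Y$ belongs to $\Fac(G)$.}
\end{equation}
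If $G'$ occurs in $Y$, then each element of $\Fac(G')$ is such a trace. Hence
$G'=G$ by (C3), which proves the first claim.

For $v\in\Fac(G)$, let $\End(v)$ be the set of last vertices of the paths of
$G$ with trace $v$. Let $v^{-1}\Fac(G)$ be the set of nonempty $v'$ with
$vv'\in\Fac(G)$. Choose $u\in\Fac(G)$ for which $|\End(u)|$ is minimal. Suppose
that $g,g'\in\End(u)$ and $v\in\Fol(g)\setminus\Fol(g')$. Then $\End(uv)$ is
nonempty and, as $G$ is deterministic, smaller than $\End(u)$. This is
impossible, so $\Fol(g)=u^{-1}\Fac(G)$ for all $g\in\End(u)$.

Call a node $(y,x,g)\in Y$ \emph{synchronized} if it is the end of a path of
$Y$ whose trace $v$ is nonempty and satisfies $\Fol(g)=v^{-1}\Fac(G)$.
Following a path of $G$ with trace $u$ by moves of $Y$, we reach a synchronized
node. A move from a synchronized node leads to a synchronized node.

Now let $(y,x,g)$ and $(y',x',g')$ be synchronized nodes with the same name,
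and let $v$ be the trace witnessing this for the first node. We can prolong its
path by a switch to $(y,x',g')$, and then by moves along any element of
$\Fol(g')$. By~\eqref{eq:fac},
\[
\Fol(g')\subseteq v^{-1}\Fac(G)=\Fol(g).
\]
By symmetry, $\Fol(g')=\Fol(g)$. The same switch then shows that $(y,x',g')$ is
synchronized. Thus the synchronized nodes form a block. Its priorities are at
least $p$, and $p>j$ because $p\ge j$ and $p\equiv i\not\equiv j$. Hence this
block is settled.\qed
\end{proof}

\begin{lemma}\label{lem:disjoint}
Every block $R$ contains settled blocks $R_G$, one for each member $G$
occurring in $R$, such that $G$ occurs in $R_G$ and no two of these blocks have
a name in common.
\end{lemma}
\begin{proof}
We use induction on $|R|$. Let $Y$ be a bottom strongly connected component of
$R$ with respect to moves and switches. Let $\mC_Y$ be the set of members
occurring in $Y$. If $(y,x,g)\in Y$ and $(y',x',g')\in R$ have the same name,
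then a switch leads to $(y,x',g')$, so this node is in $Y$. This has two
consequences. First, $Y$ is a connected block. Second, a node of $R$ that
shares its name with a node of $Y$ contains a vertex of a member of $\mC_Y$.

We find the blocks $R_G$ for $G\in\mC_Y$ inside $Y$. If the least priority of
$Y$ is congruent to $i$, we use Lemma~\ref{lem:settle}. Otherwise, we apply the
induction hypothesis to the smaller block given by Lemma~\ref{lem:shrink}.

Let $R^-$ consist of the nodes of $R$ that contain a vertex of a member outside
$\mC_Y$. If $R^-$ is nonempty, it is a block smaller than $R$, and the
induction hypothesis supplies the remaining blocks. By the second consequence
above, $R^-$ and $Y$ have no name in common.\qed
\end{proof}

\subsection{The Next Layer}

\begin{lemma}\label{lem:layer}
Let $\mD$ be a duel over $K$ whose priorities are at least $j$. There are a
deterministic graph $K'$ over $K$ and a duel $\mD'$ over $K'$ such that:
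\begin{enumerate}
\item[(a)] every priority of $\mD'$ is a priority of $\mD$ and is at least
  $j+1$;
\item[(b)] every name of $\mD'$ is a name of $\mD$, and its vertex in $K'$ lies
  above its vertex in $K$;
\item[(c)] every path of $K$ whose value is not congruent to $j$ has a suffix
  that lifts to $K'$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\mC$ is empty, then so are $K'$ and $\mD'$. Otherwise, the set of all nodes
is a block in which every member of $\mC$ occurs. Lemma~\ref{lem:disjoint}
gives settled blocks $R_G$ for all $G\in\mC$.

The vertices of $K'$ are the pairs $(G,\Fol(g))$, where $g$ is a vertex of
$G\in\mC$. Whenever $g\cdot e$ is defined, $K'$ has one edge above $e$ from
$(G,\Fol(g))$ to $(G,\Fol(g\cdot e))$. The nonempty set $\Fol(g)$ determines
the vertex of $K$ below $g$, the available edges $e$, and the sets
$\Fol(g\cdot e)$. Hence $K'$ is a well-defined deterministic graph over $K$.
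Property (c) follows from (C2).

The names of $\mD'$ are the names of the nodes in the blocks $R_G$. The name of
$(y,x,g)\in R_G$ gets the vertex $(G,\Fol(g))$. This is well defined, since the
blocks are settled and have no names in common. Every vertex of $K'$ gets a
name, and (b) holds.

Each such node contributes the plan $y$ for player $1-i$ and the plan $(x,g)$
for player $i$, both with the name of the node. By the exchange property and
the disjointness of names, the pairs of $\mD'$ are exactly the nodes of the
blocks $R_G$. The moves of $\mD'$ are the moves of these nodes, with each edge
$e$ replaced by the edge of $K'$ above it. This gives (a). Erasing the
components $g$ turns a play of either player in $\mD'$ into a play of the same
player in $\mD$, with the same priorities and a trace of the same value. Hence
$\mD'$ satisfies $(*)$.\qed
\end{proof}

\section{From Layers to Random Automata}\label{sec:random}

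Let $\mA$ be an HD automaton with $n$ states and priorities at most $d$, and
let $K_0$ be the residual graph of $L=L(\mA)$. We start with the duel of
Lemma~\ref{lem:duel} and apply Lemma~\ref{lem:layer} for $j=0,\ldots,d$. This
gives \emph{layers} $K_0,K_1,\ldots,K_{d+1}$, each deterministic over the
previous one. By (a), the last duel has no moves, so $K_{d+1}$ is empty.

Every edge of a layer inherits a letter from $K_0$, and at most one $a$-edge
leaves a vertex. From now on, we take the relation ``above'' between vertices
to be reflexive and transitive across the layers. A \emph{leaf} is a vertex
with no other vertex above it. Every vertex has a leaf above it.

The random automaton $\mP$ has the leaves as its states. Its initial state is
any leaf above the vertex $L$ of $K_0$. To define $\eta(r,a)$, take the highest
vertex that lies below or equals $r$ and has an $a$-edge. It exists, because
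all vertices of $K_0$ have $a$-edges. If it belongs to $K_\ell$, then
$\eta(r,a)=(\ell,T)$, where $T$ is the set of leaves above the target of that
edge. After reading $u$, the state of $\mP$ always lies above $u^{-1}L$.

For example, let $L$ be the set of eventually constant words over $\{a,b\}$.
One can take a single vertex with two loops for both $K_0$ and $K_1$, and let
$K_2$ consist of one vertex with an $a$-loop and one with a $b$-loop. Then
$\mP$ bets on a letter and emits $2$ as long as the bet is right. When the bet
fails, it emits $1$ and draws a new one.

\begin{lemma}\label{lem:size}
The automaton $\mP$ has at most $n$ states.
\end{lemma}
\begin{proof}
Choose a name for each leaf in the duel over its layer. Suppose that leaves $r$
of $K_j$ and $r'$ of $K_{j'}$ get the same name, where $j\le j'$. By
Lemma~\ref{lem:layer}(b), $r'$ lies above $r$. As $r$ is a leaf, $r=r'$. There
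are at most $n$ names.\qed
\end{proof}

\begin{lemma}\label{lem:faithful}
The automaton $\mP$ is faithful to $L$.
\end{lemma}
\begin{proof}
Fix a source. Consider a run whose least priority occurring infinitely often is
$\ell$. From some time on, all its priorities are at least $\ell$, and the
vertices of $K_\ell$ below its states form a path. This path has the value of
the input word. If that value is not congruent to $\ell$, then a suffix of the
path lifts to $K_{\ell+1}$ by Lemma~\ref{lem:layer}(c). So if the run and the
word have different values, there are a priority $\ell$, a time $t$, and a
vertex $v$ of $K_{\ell+1}$ such that:
\begin{enumerate}
\item at time $t$, both $v$ and the state of $\mP$ lie above the same vertex of
  $K_\ell$;
\item from time $t$ on, all priorities are at least $\ell$, and the input
  labels a path $\pi$ of $K_{\ell+1}$ starting in $v$;
\item the priority $\ell$ is emitted infinitely often.
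\end{enumerate}
There are countably many triples $(\ell,t,v)$, so it suffices to show that this
event has probability zero for each of them.

Call a transition at or after time $t$ an \emph{attempt} if it emits $\ell$,
condition~1 holds, and condition~2 holds up to and including its letter.
Whether a transition is an attempt is decided before its draw. The set from
which it draws contains a leaf above the next vertex of $\pi$. By
Lemma~\ref{lem:size}, the attempt hits such a leaf with probability at least
$1/n$, whatever has happened before. After a hit, the state stays above $\pi$
and emits priorities greater than $\ell$ for as long as $\pi$ continues. Our
event thus requires infinitely many attempts without a hit, which has
probability zero.\qed
\end{proof}

The lemmas of this section yield the following theorem.

\begin{theorem}\label{thm:random}
For every HD alternating parity automaton with $n$ states and priorities at
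most $d$, there is a random automaton with at most $n$ states and priorities at
most $d$ that is faithful to its language.
\end{theorem}

\section{Complexity}\label{sec:complexity}

Faithfulness refers to the language of $\mA$, so we do not test it directly. We
use three tests that involve only runs.

Given $\mA$ and a random automaton $\mP$, let $\mH_i$ be the following
stochastic game. In every round, the opponent of player $i$ names a letter,
$\mP$ reads it, and then the players make a step of $\mA$ on it. Player $i$
wins if the run of $\mP$ has value $1-i$ or the run of $\mA$ has value $i$. The
tests are:
\begin{description}
\item[(T0)] Player $0$ wins $\mH_0$ almost surely.
\item[(T1)] Player $1$ wins $\mH_1$ almost surely.
\item[(T2)] For every source that feeds the same letters to two copies of $\mP$
  with independent draws, the two runs almost surely have the same value.
\end{description}

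\begin{lemma}\label{lem:complete}
If $\mA$ is HD and $\mP$ is faithful to $L(\mA)$, then all three tests hold.
\end{lemma}
\begin{proof}
In $\mH_i$, player $i$ ignores $\mP$ and follows a resolver. Together with any
strategy of the opponent, this defines a source. So almost surely, if the run
of $\mP$ has value $i$, then the word has value $i$, and hence the run of $\mA$
has value $i$. In (T2), each copy almost surely agrees with the value of the
word.\qed
\end{proof}

\begin{lemma}\label{lem:sound}
If all three tests hold for some $\mP$, then $\mP$ is faithful to $L(\mA)$ and
$\mA$ is HD.
\end{lemma}
\begin{proof}
First fix a word $w$, say of value $i$. In the game $\mH_{1-i}$, let player $i$
name the letters of $w$ and force a run of $\mA$ of value $i$. Player $1-i$
still wins almost surely. Hence the run of $\mP$ on the fixed word $w$ almost
surely has value $i$.

Next take any source for $\mP$. Feed its letters also to a second copy of
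$\mP$, which the source does not see. Once the randomness of the source and of
the first copy is fixed, the second copy runs on a fixed word. By the previous
paragraph and Fubini's theorem, its run almost surely has the value of the
word. By (T2), so does the run of the first copy. Thus $\mP$ is faithful.

Finally, suppose that player $i$ has no resolver. By determinacy, the opponent
has a strategy in the letter game that always produces a word of value $i$ and
a run of value $1-i$. Let the opponent use it in $\mH_i$ against an almost
surely winning strategy of player $i$. By faithfulness, the run of $\mP$ almost
surely has value $i$. Then player $i$ loses almost surely, a
contradiction.\qed
\end{proof}

\begin{theorem}\label{thm:np}
Deciding whether a parity automaton is history-deterministic is NP-complete.
This holds for nondeterministic and for alternating automata.
\end{theorem}
\begin{proof}
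The problem is NP-hard for nondeterministic automata~\cite{Pra24}. For the
upper bound, let $\mA$ be alternating, with $n$ states and priorities at most
$d$. By Theorem~\ref{thm:random} and Lemmas~\ref{lem:complete}
and~\ref{lem:sound}, $\mA$ is HD iff the three tests hold for some random
automaton $\mP$ with at most $n$ states and priorities at most $d$. We guess
$\mP$.

A position of $\mH_i$ consists of a state of $\mP$, a state of $\mA$, and,
inside a round, a letter and a subformula of $\delta$. So the game has
polynomial size. Moves that emit no priority of $\mP$ or of $\mA$ get the
neutral priority $d+1$ in that component. The objective of player $i$ is a
disjunction of two parity objectives. By (F1), we may guess a pure memoryless
strategy for player $i$. Fixing it leaves an MDP controlled by the opponent. By
(F2), we can check in polynomial time that the opponent cannot obtain the value
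$i$ for $\mP$ and $1-i$ for $\mA$ with positive probability. Test (T2) is
decided by (F2) in the MDP whose states are pairs of states of $\mP$ and whose
actions are letters.\qed
\end{proof}

The certificate is itself a way to resolve the choices. A player simulates
$\mP$ and follows the memoryless strategy from $\mH_i$. As $\mP$ is faithful,
we get the following.

\begin{corollary}\label{cor:mem}
In an HD parity automaton with $n$ states, each player has a randomized
strategy with at most $n$ memory states that wins the letter game of this
player almost surely.
\end{corollary}

In contrast, pure resolvers can need exponential memory already for co-B\"uchi
automata~\cite{KS15}. It also matters that history-determinism of alternating
automata speaks about both players. Deciding whether just player $0$ has a
resolver is PSPACE-hard~\cite{BKLS20}.

\section{Beyond Parity Conditions and Beyond Games}\label{sec:beyond}

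We now change first the acceptance condition and then the application. In both
cases, recognition becomes harder.

\subsection{Generalized Rabin Acceptance}

A \emph{generalized Rabin pair}, as used in~\cite{BBKS13}, consists of a set of
transitions that must be taken finitely often and a list of sets that must each
be visited infinitely often. A run is accepting if it satisfies one of the
given pairs. History-determinism is defined by the same letter game as before.

\begin{proposition}\label{prop:rabin}
Deciding history-determinism of nondeterministic automata with generalized
Rabin acceptance is PSPACE-hard.
\end{proposition}
\begin{proof}
A \emph{win-set game} is played on a graph with a set $W$ of vertices and a
listed family $\mF\subseteq2^W$. Player $0$ wins if the vertices of $W$ visited
infinitely often form a set in $\mF$. Deciding the winner is
PSPACE-complete~\cite{HD05}. By adding two vertices, we may assume that the
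game starts in a vertex of player $1$ whose only edge leads to a vertex of
player $0$ with two parallel outgoing edges.

The automaton reads edges. Its states are the vertices of player $1$, the edges
leaving vertices of player $0$, and an accepting sink. A vertex expects any of
its outgoing edges, and an edge expects itself. On an expected edge with target
$v$, the automaton moves to $v$ if $v$ belongs to player $1$, and to any edge
leaving $v$ otherwise. On an unexpected edge it moves to the sink. Each
$F\in\mF$ gives a pair stating that every vertex of $F$ is entered infinitely
often and the set $W\setminus F$ only finitely often.

Every word is accepted, since the first guess can be made wrong on purpose. A
resolver must therefore produce an accepting run on every word. Such a resolver
exists iff player $0$ wins the game.\qed
\end{proof}

\subsection{Good-for-MDP Automata}

Let $\mN$ be a nondeterministic B\"uchi automaton, and let $M$ be a finite MDP
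whose states are labelled by letters. In the product $M\times\mN$, a controller
in the state $(s,q)$ chooses an action of $s$ and a transition of $q$ on the
label of $s$. Then the successor of $s$ is drawn. The controller wins if
accepting states of $\mN$ are visited infinitely often, and loses if no
transition is available. The automaton is \emph{good-for-MDPs} if, for every
$M$, the optimal probability of winning equals the optimal probability of
producing a word of $L(\mN)$ in $M$~\cite{HPSSTW20,STZ23}. It is \emph{weak} if
no strongly connected component contains both accepting and non-accepting
states.

We fix an alternating Turing machine that decides an EXPTIME-complete language
in polynomial space~\cite{CKS81}. By standard normalizations, it has the
following form on a given input.
\begin{itemize}
\item Configurations are words $C=C_1\ldots C_m\in\Gamma^m$, where $\Gamma$ is
  fixed and $m$ is polynomial in the length of the input.
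\item Each configuration has a $0$-successor and a $1$-successor. The $k$-th
  symbol of the $b$-successor is $f(C_{k-1},C_k,C_{k+1},b)$ for a fixed
  function $f$, where $C_0$ and $C_{m+1}$ stand for a boundary symbol.
\item Players $0$ and $1$ choose the bits $b$ alternately, and player $0$
  starts. Every computation reaches a halting configuration, which is its own
  successor.
\item A configuration is rejecting iff it contains a symbol of a fixed set
  $\Gamma_{\!r}\subseteq\Gamma$. The initial configuration is not rejecting.
\end{itemize}
If the input is accepted, player $0$ can avoid rejecting configurations
forever. Otherwise, player $1$ can force one within some number $T\ge1$ of
steps.

We use the alphabet $\Sigma=\Gamma\uplus\{0,1,\#\}$. A \emph{session} is a
finite or infinite word $\#\,b_1C^1b_2C^2\ldots$ with at least one
configuration, where $C^t$ is the $b_t$-successor of $C^{t-1}$ and $C^0$ is the
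initial configuration. An \emph{error} is a factor of one of these forms:
\begin{enumerate}
\item $\#$ followed by a letter that is not a bit;
\item a bit followed at a distance $k\in\{1,\ldots,m\}$ by a letter outside
  $\Gamma$, or at the distance $m+1$ by a letter in $\Gamma$;
\item $\#\,b$ followed at a distance $k\in\{1,\ldots,m\}$ from $b$ by a letter
  other than the $k$-th symbol of the $b$-successor of $C^0$;
\item $b'\,C_1\ldots C_m\,b\,C_1'\ldots C_k'$, where $b',b$ are bits,
  $1\le k\le m$, and $C_k'\neq f(C_{k-1},C_k,C_{k+1},b)$.
\end{enumerate}
An infinite word starting with $\#$ is a concatenation of sessions iff it
contains no error. The errors are described by $O(m)$ patterns of length
$O(m)$, each of which prescribes at most six letters and allows any letter at
the other positions.

The automaton $\mN$ starts in a state $\wait$, which has a loop on every
letter. It has two further parts.
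\begin{itemize}
\item The \emph{detector} has a chain of states for each pattern. From $\wait$,
  the automaton may enter a chain on the first letter of the pattern. It
  returns to $\wait$ at the first mismatch, and it moves to an accepting sink
  if the pattern is completed.
\item The \emph{predictor} has four states $\idle$, $g_0$, $g_1$, and $\opp$.
  From $\wait$, the automaton may move to $\idle$ on any letter. On $\#$, each
  of the four states moves to $g_0$ or $g_1$. The state $\idle$ loops on all
  other letters. The state $g_b$ moves to $\opp$ on the bit $b$, and to $\idle$
  on the other bit. The state $\opp$ moves to $g_0$ or $g_1$ on either bit. The
  states $g_0$, $g_1$, and $\opp$ loop on $\Gamma\setminus\Gamma_{\!r}$ and
  have no transition on $\Gamma_{\!r}$.
\end{itemize}
The accepting states are the sink and the four states of the predictor. Thus
$\mN$ is weak, and it can be built in polynomial time.

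The automaton accepts every word. A word with an error is accepted by the
detector. On any other word, each $\#$ is followed by a bit. The predictor can
then guess the opposite bit and return to $\idle$ at once.

\begin{lemma}\label{lem:gfmyes}
If the machine accepts its input, then $\mN$ is good-for-MDPs.
\end{lemma}
\begin{proof}
As $L(\mN)=\Sigma^\omega$, we must win almost surely in every product
$M\times\mN$. Fix one action in each state of $M$, which turns $M$ into a
finite Markov chain. The controller stays in $\wait$ until this chain enters a
bottom strongly connected component $B$, which happens almost surely.

Suppose that some finite path of $B$ is labelled by an error. Whenever the
Markov chain is in the first state of this path and the automaton is in
$\wait$, the controller enters the chain of states for that error. Each trial
reaches the sink with probability bounded away from zero, and a failed trial
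returns to $\wait$. So the sink is reached almost surely.

Otherwise, the controller moves to $\idle$. The remaining word contains no
error, so from its first $\#$ on, if there is one, it is a concatenation of
sessions. In each session, the controller chooses between $g_0$ and $g_1$
according to a winning strategy of player $0$. Until a guess is contradicted,
the session is a computation consistent with that strategy, and no symbol of
$\Gamma_{\!r}$ appears. After a contradicted guess, the automaton is in $\idle$
until the next $\#$. Hence the run stays in the predictor forever.\qed
\end{proof}

\begin{lemma}\label{lem:gfmno}
If the machine rejects its input, then there is a finite Markov chain $M$ such
that every controller wins in $M\times\mN$ with probability zero.
\end{lemma}
\begin{proof}
Let $M$ produce sessions with exactly $T$ bits each, one after another. Each
bit is drawn uniformly at the moment it is emitted. A state of $M$ records only
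the part of the current session emitted so far, so $M$ is finite.

No error ever appears, so the controller can win only by staying in the
predictor. Consider a session that starts while the automaton is in the
predictor. Every guess is made before the corresponding bit is drawn.
Therefore, whatever has happened before, the following has probability at least
$2^{-T}$: until the first rejecting configuration, each bit of player $0$
equals the guess, and each bit of player $1$ follows the winning strategy of
player $1$. In this case a symbol of $\Gamma_{\!r}$ is read in $g_0$, $g_1$, or
$\opp$, and the controller loses. This happens almost surely in some
session.\qed
\end{proof}

Membership in EXPTIME is proved in~\cite{STZ23}. Together with the two lemmas,
this gives our last result.

\begin{theorem}\label{thm:gfm}
Deciding whether a nondeterministic B\"uchi automaton is good-for-MDPs is
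EXPTIME-complete. Hardness holds for weak automata over a fixed alphabet that
accept every word.
\end{theorem}

\section{Conclusion}

We have determined how hard it is to recognize that determinization can be
skipped. For parity automata used in games, the question is NP-complete, and a
positive answer comes with a randomized resolver whose memory is no larger than
the automaton. For B\"uchi automata used with MDPs, the question is
EXPTIME-complete, so it provably has no polynomial algorithm. Our construction
of the random automaton starts from resolvers of possibly exponential size and
serves only to prove that a certificate exists. We have not investigated how to
find such certificates efficiently in practice.

\end{document}
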